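# The projective Lichnerowicz conjecture in arbitrary signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every projective flow on a closed or geodesically complete pseudo-Riemannian manifold of indefinite signature is affine. Together with Matveev's Riemannian theorem, this proves the projective Lichnerowicz–Obata conjecture in every dimension and signature. For closed indefinite manifolds of dimension $n$ we also prove Zeghib's stronger conjecture: the affine group has finite index in the projective group. The index is at most $2n$, and this is sharp for odd $n$.

## 1. Introduction

Throughout, $(M,g)$ is a smooth connected pseudo-Riemannian manifold of dimension $n\ge2$. The group $\mathrm{Proj}(M,g)$ consists of the diffeomorphisms preserving unparametrized geodesics. Its subgroup $\mathrm{Aff}(M,g)$ preserves the Levi-Civita connection.

Lie asked which metrics admit projective symmetries. Locally there are many, as the solution of his problem by Bryant, Manno and Matveev [BMM] shows. The *projective Lichnerowicz conjecture* is the expected global answer:

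> If $M$ is closed or $g$ is geodesically complete, then every connected group of projective transformations is affine, unless a constant multiple of $g$ is Riemannian of constant curvature $1$.

See [MM] for the closed version and [KM] for the complete one. In indefinite signature neither contains the other. Zeghib [Z] conjectured more strongly that $\mathrm{Proj}/\mathrm{Aff}$ is finite for closed $M$, with the same exception.

**Previous results.**

- For Riemannian metrics the conjecture was proved by Matveev [M1]. For closed Riemannian manifolds Zeghib [Z] proved finiteness of the index, and Matveev [M2] lowered the bound to $2$.
- Kiosak–Matveev [KM] and Matveev–Mounoud [MM] settled metrics of degree of mobility at least three (see T1 and T2 below).
- For closed Lorentzian manifolds the conjecture was proved by Matveev [M3] for $n=2$, and by Bolsinov, Matveev and Rosemann [BMR] for all $n$. The latter identify Jordan blocks with nonconstant eigenvalues as the obstacle in other signatures.

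**New results.**

**Theorem A.** *If $M$ is closed and $g$ is indefinite, then $[\mathrm{Proj}(M,g):\mathrm{Aff}(M,g)]\le 2n$. In particular, every projective vector field is affine. Equality occurs in every odd dimension.*

**Theorem B.** *If $g$ is indefinite and geodesically complete, then every complete projective vector field is affine.*

With the Riemannian results, these prove both versions of the conjecture, and Zeghib's conjecture for closed manifolds. To my knowledge, Theorem B and the finiteness in Theorem A are new even for Lorentzian metrics. By contrast, the conformal Lichnerowicz conjecture fails in higher signature [F]. We do not address Zeghib's further question about discrete groups on complete noncompact manifolds.

In the closed case, a Jordan block with nonconstant eigenvalue yields a volume-preserving flow with a strictly monotone function, contradicting Poincaré recurrence. Bronshtein's theorem on real-rooted polynomials then replaces the Riemannian ordering of eigenvalues. In the complete case, we steer the eigenvalues along broken geodesics into impossible configurations.

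## 2. Background

Write $\langle\ ,\ \rangle$ for $g$, extended complex bilinearly. Put $(X\otimes Y)Z=\langle Y,Z\rangle X$ and $X\odot Y=\frac12(X\otimes Y+Y\otimes X)$. Let $\mathcal S=\mathcal S(g)$ be the space of self-adjoint endomorphism fields $L$ satisfying Sinjukov's equation
$$\nabla_XL=X\odot\Lambda,\qquad \Lambda=\operatorname{grad}\operatorname{tr}L.\tag{1}$$
Its dimension is the *degree of mobility*. For $L\in\mathcal S$ put
$$\chi(z)=\det(z-L),\quad R_z=(z-L)^{-1},\quad K_z=\chi(z)R_z,\quad I_X(z)=\langle K_zX,X\rangle .$$
Both $K_z$ and $I_X(z)$ are polynomials in $z$. The following facts are standard [EM, KM, Z].

- The space $\mathcal S$ is finite-dimensional. An element of $\mathcal S$, or a polynomial integral of the geodesic flow, that vanishes over an open set vanishes identically.
- The metrics with the same unparametrized geodesics as $g$ are exactly the metrics $g_B=|\det B|^{-1}g(B^{-1}\cdot,\cdot)$, with $B\in\mathcal S$ everywhere invertible. The connections of $g$ and $g_B$ agree if and only if $\operatorname{tr}B$ is constant.
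- We have $\mathcal S(g_B)=\mathcal S(g)B^{-1}$. Thus $\mathrm{Proj}$ acts linearly on $\mathcal S$ by $L\mapsto(f^*L)B$, where $f^*g=g_B$.
- The polynomial $I_{\dot\gamma}$ is constant along every geodesic $\gamma$.

We use four published theorems.

**T1** [MM, Corollary 5.2]. If $M$ is closed, $g$ is indefinite, and some $g_B$ has a different connection from $g$, then $\dim\mathcal S=2$.

**T2** [KM, Theorem 1]. The same holds if, instead of $M$ being closed, $n\ge3$ and both $g$ and $g_B$ are complete.

**T3** (Bronshtein [B]; see [PR]). If a monic polynomial with smooth coefficients on a manifold has only real roots, then its ordered roots are locally Lipschitz.

**T4** (Koenigs; see [BMM, §2.2.4]). A connected surface with five linearly independent quadratic integrals has constant curvature.

If $f\in\mathrm{Proj}$ preserves a plane $\operatorname{span}(1,L)\subset\mathcal S$, then for some constants $a,b,c,d$,
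$$f^*g=g_{cL+d},\qquad f^*L=h_f(L),\qquad h_f(z)=\frac{az+b}{cz+d}.\tag{2}$$
So $h_f$ maps the eigenvalues of $L$ at $x$ to those at $f(x)$. This device goes back to Fubini and Solodovnikov for flows, and to [Z] for discrete groups.

## 3. Local computations

Fix $L\in\mathcal S$. Much of Lemmas 1 and 2 is implicit in the normal forms of Levi-Civita and Bolsinov–Matveev [BM]; we give direct proofs. From (1),
$$\operatorname{grad}\log\chi(z)=-R_z\Lambda.\tag{3}$$

A *cluster* is the group of eigenvalues inside a fixed contour that locally avoids the spectrum. Its spectral projector $\Pi$ and the symmetric polynomials in its eigenvalues are smooth. By (3), the gradients of these polynomials lie in $E=\operatorname{im}\Pi$.

The bundle $E$ is involutive. Indeed, for sections $X,Y$ of $E$, the tensor $\mathrm{II}(X,Y)=(1-\Pi)\nabla_XY$ satisfies
$$\mathrm{II}(X,LY)-L\,\mathrm{II}(X,Y)=\tfrac12\langle X,Y\rangle(1-\Pi)\Lambda .$$
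The unique solution is $\frac1{4\pi i}\oint\langle X,R_zY\rangle R_z(1-\Pi)\Lambda\,dz$, which is symmetric in $X,Y$.

Call an open set *regular* if the number of distinct eigenvalues is locally constant on it. There the distinct eigenvalues $\rho_i$ are locally smooth, with constant multiplicities $k_i$. For $v_i=\operatorname{grad}\rho_i$, equation (3) gives
$$Lv_i=\rho_iv_i,\qquad \Lambda=\textstyle\sum k_iv_i .$$
In particular, different $v_i$ are orthogonal.

Fix one eigenvalue $\rho$, with multiplicity $k$, gradient $v$, projector $\Pi$ and generalized eigenspace $E$. Put
$$N=L-\rho,\qquad A=\nabla v,\qquad \Delta=\prod_{\rho_j\ne\rho}(\rho-\rho_j)^{k_j}.$$
Then $K_\rho=\Delta N^{k-1}\Pi$. Differentiating $Nv=0$ and taking adjoints gives
$$AN=v\otimes v-\tfrac12v\otimes\Lambda-\tfrac k2\langle v,v\rangle.\tag{4}$$
Since $d\rho_j(NY)=(\rho_j-\rho)\langle v_j,Y\rangle$, we also have
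$$d\log\Delta(NY)=\langle\Lambda-kv,Y\rangle.\tag{5}$$

**Lemma 1.** *Suppose $k=1$ and $v\neq0$. Then $F=\Delta\langle v,v\rangle$ is nonzero, $dF\wedge d\rho=0$, and*
$$(\Delta\,d\rho(X))^2=F\,I_X(\rho).\tag{6}$$
*In the situation (2), with $\det(cL+d)>0$, the values of $F$ for corresponding eigenvalues satisfy*
$$F\circ f=\Big(\frac{ad-bc}{c\rho+d}\Big)^{n+1}F.\tag{7}$$

*Proof.* The line $E$ is nondegenerate, so $F\ne0$ and $\Pi=v\otimes v/\langle v,v\rangle$. This gives (6). By (4), $d\log\langle v,v\rangle(NY)=-\langle\Lambda-v,Y\rangle$. So by (5), $dF$ vanishes on $\operatorname{im}N=\ker d\rho$.

Put $\delta=ad-bc$ and $B=cL+d$. Passing from $x$ to $f(x)$ multiplies $\langle v,v\rangle$ by $\delta^2(c\rho+d)^{-3}\det B$, and $\Delta$ by $\delta^{n-1}(c\rho+d)^{2-n}/\det B$. This gives (7). ∎

**Lemma 2.** *Suppose $k\ge2$, and work on an open set where $v\ne0$.*

(a) *$K_\rho=\Delta^2U\,v\otimes v$ for a smooth function $U$. The set $\{U\ne0\}$ is dense, and it is the set where $N|_E$ is a single Jordan block.*

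(b) *$\langle v,v\rangle=0$, $\nabla_vv=0$, $\operatorname{div}v=0$ and $A(v^\perp)\subset\mathbb Cv$. All eigenvalues are constant along $v$.*

(c) *$dU(NY)=(2k-2)U\langle v,Y\rangle$. Hence $dU$ vanishes on $E^\perp$, and $dU(v)$ equals $2/\Delta$ if $k=2$ and $0$ if $k\ge3$.*

(d) *The tensor $\Delta^{2k-2}U^{k-2}v^{\otimes(4k-4)}$ is parallel in the directions of $v^\perp$.*

(e) *If $k\ge3$, $w^2=U\neq0$ and $X\perp v$, then*
$$(\Delta\,dw(X))^2=(k-1)^2\Delta\langle N^{k-3}\Pi X,X\rangle=\tfrac12(k-1)^2I_X''(\rho).$$

*Proof.* (a) The nilpotency index $m$ of $N|_E$ is locally constant on a dense open set. There, differentiate $N^mX=0$ along a section $X$ of $E$ and pair with $X$. By (1) and $Nv=0$, the result is
$$(k-m)\langle v,X\rangle\langle N^{m-1}X,X\rangle=0 .$$
Hence $m=k$, and $K_\rho$ is self-adjoint with image $\mathbb Cv$. Continuity gives (a). Where $U\ne0$ we have $\operatorname{im}N=v^\perp$, and it suffices to prove the remaining identities there.

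(b) Applying (4) to $v$ gives $(1-k)\langle v,v\rangle=0$. So $v$ is a null gradient, and $Av=0$. With $a=\langle v,Y\rangle$ and $b=\langle\Lambda-kv,Y\rangle$, equation (4) reads
$$\nabla_{NY}v=-\tfrac12\big((k-2)a+b\big)v.\tag{8}$$
Thus $A$ maps the tangent space into $v^\perp$, maps $v^\perp$ into $\mathbb Cv$, and kills $v$. So $\operatorname{tr}A=0$.

(c) By (1), $\nabla_XK_z=\chi(z)\big(R_zX\odot R_z\Lambda-\langle R_z\Lambda,X\rangle R_z\big)$. Since $R_zN=(z-\rho)R_z-1$, we get
$$\nabla_{NY}K_z=(z-\rho)\nabla_YK_z+\langle\Lambda,Y\rangle K_z-Y\odot K_z\Lambda .$$
As $K_\rho\Lambda=0$ and $d\rho(NY)=0$, this gives $\nabla_{NY}K_\rho=(ka+b)K_\rho$. Comparison with (5) and (8) gives the formula for $dU(NY)$. To compute $dU(v)$, write $v=NY$ with $Y\in E$. Then $\langle v,Y\rangle$ is $1/(\Delta U)$ if $k=2$, and $0$ otherwise.

(d) This follows from (5), (8) and (c).

(e) Write $X=NY$. By (c), $(\Delta\,dw(X))^2=(k-1)^2\langle K_\rho Y,Y\rangle$, which is the first equality. For the second, use $R_z\Pi=\sum_j(z-\rho)^{-j-1}N^j\Pi$ to read off the coefficient of $(z-\rho)^2$ in $I_X$. ∎

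Where $U\neq0$, the space $E$ has a *canonical frame* $e_1,\dots,e_k$, with
$$Ne_j=e_{j-1}\quad(e_0=0),\qquad \langle e_i,e_j\rangle=\varepsilon\,\delta_{i+j,k+1}.$$
For real $\rho$ the frame is real and $\varepsilon=\pm1$ is determined; otherwise take $\varepsilon=1$. The frame is locally smooth and unique up to a common sign.

**Lemma 3.** *If $\rho$ is real and $k\ge2$, there is a smooth function $J$ on $\{v\ne0,\ U\ne0\}$ with $dJ(v)\neq0$ everywhere.*

*Proof.* Fix the sign of the frame by $\kappa=d\rho(e_k)>0$, so that $v=\varepsilon\kappa e_1$. For $X\in E$, define a skew endomorphism $\omega_X$ of $E$ by $\omega_Xe_j=\Pi\nabla_Xe_j$. Equation (1) gives
$$[\omega_X,N]=k\,X\odot v-\langle v,X\rangle\quad\text{on }E.$$
This determines $\omega_X$, because an endomorphism commuting with $N|_E$ is a polynomial in $N$, hence self-adjoint. Substitution shows that, for $j<k$,
$$\omega_{e_j}=\tfrac k2(v\otimes e_{j+1}-e_{j+1}\otimes v),\qquad \omega_{e_k}e_j=(j-\tfrac k2)\kappa\,e_{j+1},\qquad \omega_{e_k}e_k=0 .$$
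Since $E$ is involutive, $[e_j,e_k]=-j\kappa\,e_{j+1}$.

Put $J_0=\rho$ and $J_{m+1}=e_k(J_m)$. For $j<k$,
$$e_j(J_{m+1})=e_k(e_jJ_m)-j\kappa\,e_{j+1}(J_m).$$
By induction on $m\le k-1$, we have $e_j(J_m)=0$ for $j<k-m$, and $e_{k-m}(J_m)$ is nowhere zero. Take $J=J_{k-1}$. ∎

The next lemma will finish both proofs. Let $E_0$ and $E_1$ be the generalized eigenspaces of $L$ for $0$ and $1$.

**Lemma 4.** *Suppose all eigenvalues of $L$ on $M$ lie in $[0,1]$. Let $x_j\to p$, and suppose that near each $x_j$*
$$\chi(z)=z^{m_0}(z-1)^{m_1}(z-\rho),\qquad 0<\rho<1,\tag{9}$$
*with $m_0,m_1$ fixed and $\rho(x_j)\to0$. Then $\langle v,v\rangle/\rho$ is bounded along the sequence. If it tends to $\lambda\ne0$, then $\lambda g$ is positive definite on $E_0(x_j)$ for large $j$.*

*Proof.* Near $p$, the sum $r$ of the cluster of eigenvalues near $0$ is smooth and nonnegative. It vanishes at $p$ and equals $\rho$ near $x_j$. A nonnegative smooth function locally satisfies $\|dr\|^2\le Cr$, which proves boundedness.

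Assume $m_0>0$ and put $A=\nabla\operatorname{grad}r$. By (4), $A=\frac12\langle v,v\rangle(\rho-L)^{-1}$ on $E_0(x_j)$. The only eigenvalue of this restriction tends to $\lambda/2$. Let $V$ be the generalized eigenspace of $A_p$ for $\lambda/2$.

The form $\langle A_p\cdot,\cdot\rangle$ is nondegenerate on $V$. It is nonnegative because $p$ is a minimum of $r$. So it is positive definite on $V$. The operator $A_p|_V$ is symmetric for this form, hence equals $\lambda/2$. Therefore $\lambda g>0$ on $V$.

By continuity, $\lambda g>0$ on the spectral subspace of $A_{x_j}$ for the eigenvalues near $\lambda/2$. That subspace contains $E_0(x_j)$. ∎

## 4. Closed manifolds

Let $M$ be closed and $L\in\mathcal S$. The first lemma is due to Bolsinov and Matveev [BM]; we include a proof.

**Lemma 5.** *The nonreal eigenvalues of $L$ are constant, with constant multiplicities.*

*Proof.* Let $z_0$ be a nonreal eigenvalue with the largest imaginary part over $M$, and let $x$ be any point where it occurs. Consider its cluster near $x$, with bundle $E$ and power sums $p_m=\sum(\rho_i-z_0)^m$.

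Both $E$ and $E\oplus\bar E$ are involutive, so the leaves of the real part of $E\oplus\bar E$ are complex manifolds. As $\operatorname{grad}p_m\in E$, each $p_m$ is holomorphic on these leaves and constant along the orthogonal foliation.

Now $\operatorname{Im}p_1\le0$ and $p_1(x)=0$, so $p_1=0$ near $x$. Then every $\rho_i-z_0$ is real. So every $p_m$ is real, hence constant, hence zero. Thus the multiplicity of $z_0$ is locally constant on $M$. Discard $z_0$ and $\bar z_0$, and repeat. ∎

Let $\Omega$ be the set where the number of distinct eigenvalues is maximal. It is open and regular, and membership in it depends only on $\chi$.

**Proposition 6.** *Every multiple eigenvalue is locally constant on $\Omega$.*

*Proof.* Suppose a multiple eigenvalue $\rho$ is not. By Lemma 5 it is real, so it is globally defined on a component $\Omega_0$ of $\Omega$. By Lemma 2(b), $\chi$ is constant along $v$. Each orbit of $v$ therefore stays in a compact subset of $\Omega_0$. Hence the flow of $v$ is complete, and it preserves the finite volume of $g$.

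If $k=2$, then $U$ is strictly monotone along every orbit in the invariant open set $\{v\ne0\}$. If $k\ge3$, the nonempty open set $\{v\ne0,\ U\ne0\}$ is invariant by Lemma 2(c), and $J$ is strictly monotone along its orbits. Both cases contradict Poincaré recurrence. ∎

### Proof of the bound in Theorem A

Suppose the index exceeds $2n$. By T1, $\mathcal S=\operatorname{span}(1,L)$ with $\operatorname{tr}L$ nonconstant.

**Step 1: a hyperbolic element.** This step follows [Z]. Let $\Sigma$ be the set of all real eigenvalues of $L$ over $M$. By Lemma 5, it is a union of at most $n$ compact intervals, not all of which are points. The maps $h_f$ permute its nondegenerate components.

If $h_f=\mathrm{id}$, then $f$ is affine. So there are more than $2n$ maps $h_f$. Hence some $h_f\neq\mathrm{id}$ preserves a nondegenerate component and fixes its endpoints. After an affine change of $L$, this component is $[0,1]$. Replacing $f$ by $f^{\pm2}$, we have
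$$f^*g=g_B,\qquad B=d(1-L)+aL,\qquad \frac{h_f(z)}{1-h_f(z)}=\epsilon\,\frac z{1-z},$$
where $0<a<d$ and $\epsilon=a/d$.

The boundary points of $\Sigma$ and the nonreal eigenvalues form a finite $h_f$-invariant set, which must lie in $\{0,1\}$. So all eigenvalues lie in $[0,1]$.

**Step 2: only one eigenvalue moves.** The polynomials $\chi(z^2)$ and $\chi(1-z^2)$ have only real roots. By T3 and compactness, $\sqrt\rho$ and $\sqrt{1-\rho}$ are Lipschitz for each ordered eigenvalue $\rho$. So on $\Omega$,
$$|\langle v,v\rangle|\le C\rho(1-\rho).\tag{10}$$

Some eigenvalue $\rho$ has $d\rho\ne0$ at some $x\in\Omega$. Otherwise $\chi$ would be constant on the closure of a component of $\Omega$; that component would be all of $M$, and $\operatorname{tr}L$ would be constant. At any such $x$ we have $0<\rho<1$, and $\rho$ is simple by Proposition 6.

Let $m_0,m_1$ be the multiplicities of $0,1$ at $x$, and put $\ell=n-m_0-m_1\ge1$. Choose real $\alpha,\beta$ with
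$$\alpha+\beta=n+1,\qquad a^\alpha d^\beta=(ad)^{n+1}.$$
By (7), $F/(\rho^\alpha(1-\rho)^\beta)$ has the same nonzero value at all the points $x_j=f^j(x)\in\Omega$.

As $j\to+\infty$, each eigenvalue $\rho_i\in(0,1)$ satisfies $\rho_i(x_j)\sim\epsilon^j\rho_i(x)/(1-\rho_i(x))$. Therefore, along this sequence,
$$|\Delta|\asymp\rho^{m_0+\ell-1},\qquad |\langle v,v\rangle|\asymp\rho^{\alpha-m_0-\ell+1}.$$
Now (10) gives $\alpha\ge m_0+\ell$. Letting $j\to-\infty$ gives $\beta\ge m_1+\ell$. Adding these, $n+1\ge n+\ell$. Thus
$$\ell=1,\qquad\alpha=m_0+1,\qquad\beta=m_1+1 .$$

**Step 3: the metric is definite.** Step 2 applies to all points near $x$, so (9) holds near each $x_j$. Moreover, $\langle v,v\rangle=\lambda\rho(1-\rho)$ at every $x_j$, with a single constant $\lambda\ne0$.

Apply Lemma 4 to $L$ and to $1-L$, along convergent subsequences as $j\to\pm\infty$. It shows that $\lambda g>0$ on some $E_0(x_j)$ and on some $E_1(x_{j'})$.

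The map $f$ preserves the signatures of $E_0$ and $E_1$. Indeed, $B$ has positive eigenvalues, so the forms $g_{1-s+sB}$, $0\le s\le1$, are nondegenerate on both spaces. Hence $\lambda g>0$ on each summand of the orthogonal decomposition $T_xM=E_0\oplus\mathbb Rv\oplus E_1$. This contradicts indefiniteness and proves the bound.

The statement about vector fields follows because $\mathbb R$ has no proper subgroup of finite index. ∎

### Sharpness

Let $n$ be odd. On the torus with coordinates $x_i\in\mathbb R/2\pi\mathbb Z$, $i\in\mathbb Z/n$, put $\theta_i=2\pi i/n+\eta\sin x_i$ with $\eta>0$ small. Define
$$g^\varphi=\frac1{\prod_j\cos(\theta_j+\varphi)}\sum_i\frac{\prod_{j\ne i}\sin(\theta_i-\theta_j)}{\cos(\theta_i+\varphi)}\,dx_i^2 .$$
Since $n$ is odd, this is a smooth indefinite metric for $\varphi$ near $\frac{2\pi}n\mathbb Z$.

With $\rho_i=\tan\theta_i$, we have $g^0=\sum_i\prod_{j\ne i}(\rho_i-\rho_j)\cos^{n-3}\theta_i\,dx_i^2$. This is Levi-Civita's normal form, so $L=\operatorname{diag}(\rho_i)$ solves (1) for $g^0$. Also $g^\varphi=\pm(g^0)_{\cos\varphi-L\sin\varphi}$. So all the $g^\varphi$ have the same unparametrized geodesics. Two of them have the same connection only if their parameters agree modulo $\pi$.

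Cyclic shifts of the coordinates change $\varphi$ by multiples of $2\pi/n$. The map $(x_i)\mapsto(-x_{-i})$ changes its sign. For small $\varphi\neq0$, the connection of $g^\varphi$ thus has $2n$ different images under $\mathrm{Proj}$. ∎

## 5. Complete manifolds

Let $g$ be complete and indefinite.

**Lemma 7.** *Let $L\in\mathcal S$, and suppose some $t\in\mathbb R$ is nowhere an eigenvalue of $L$. Then $\Lambda$ is orthogonal to every totally null $L$-invariant subspace $W\subset T_xM$.*

*Proof.* We first show that $H=\nabla\Lambda$ preserves every $L$-invariant subspace, at every point (compare [BKM]). The Ricci identity for (1) is
$$[\mathrm{Rm}(Y,Z),L]=Z\odot HY-Y\odot HZ .$$
Taking the trace against a self-adjoint $C$ that commutes with $L$ gives $HC=CH$.

Given a vector $X$, let $p$ be the monic polynomial of least degree with $p(L)X=0$. Write $(p(y)-p(z))/(y-z)=\sum c_{ij}y^iz^j$. Then $C=\sum c_{ij}L^iX\otimes L^jX$ is self-adjoint and commutes with $L$. Its image is the cyclic subspace of $X$, so $H$ preserves that subspace.

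Now transport $W$ parallelly along the geodesic with initial velocity $X\in W$. For parallel $Y\in W$ we have $\nabla_X(LY)=\frac12\langle\Lambda,Y\rangle X$, so $W$ stays invariant. Hence $\frac d{ds}\langle\Lambda,Y\rangle=\langle HX,Y\rangle=0$. In a parallel frame, $L|_W$ therefore changes by $\frac s2X\otimes\Lambda_x$. So $\det(t-L|_W)$ is multiplied by
$$1-\tfrac s2\langle\Lambda,R_tX\rangle_x .$$
This never vanishes for $s\in\mathbb R$, so $\langle\Lambda,R_tX\rangle=0$. Finally, $R_tW=W$. ∎

### Proof of Theorem B

Suppose $\xi$ generates a projective flow $\phi_\tau$ that is not affine. The flow preserves a plane $\operatorname{span}(1,L)\subset\mathcal S$. For $n\ge3$ this follows from T2, and for $n=2$ it is proved in §6. The function $\operatorname{tr}L$ is nonconstant.

Differentiating (2) at $\tau=0$ shows that the eigenvalues evolve along the flow by
$$\frac{d\rho}{d\tau}=q(\rho),\qquad q(z)=b'+(a'-d')z-c'z^2 .$$
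Here $c'\ne0$ because the flow is not affine. Real eigenvalues solve this equation for all time, so they lie in the convex hull of the real roots of $q$. After an affine change of $L$ and a rescaling of $\xi$, we have $c'=1$, and the set of real roots is $\emptyset$, $\{0\}$ or $\{0,1\}$. In all cases **every real eigenvalue lies in $[0,1]$**, so Lemma 7 applies.

Call an eigenvalue *moving* if it is not a root of $q$. Let $\ell\ge1$ be the largest number of moving eigenvalues at a point, counted with multiplicity. Among the points attaining $\ell$, let $\Omega$ now consist of those with the most distinct moving eigenvalues.

The set $\Omega$ is open and regular, and membership in it depends only on $\chi$. On $\Omega$ the nonmoving eigenvalues are locally constant, and the moving ones have $d\rho(\xi)=q(\rho)\neq0$.

For a simple moving eigenvalue $\rho_i$, Lemma 1 gives
$$d\log F_i=(n+1)\frac{a'-\rho_i}{q(\rho_i)}\,d\rho_i.\tag{11}$$
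So on the universal cover of a component of $\Omega$, $F_i$ is a fixed analytic function of $\rho_i$. This function continues analytically, without zeros, along any path avoiding the roots of $q$.

**Step 1: no moving eigenvalue on $\Omega$ has multiplicity two.** Suppose $\rho$ does. Let $V=\lambda v$ with $\lambda\in\mathbb R$ if $\rho$ is real, and $V=\lambda v+\bar\lambda\bar v$ with $\lambda\in\mathbb C$ otherwise.

The field $V$ is a null gradient, so its integral curves are geodesics. Along them $\chi$ is constant, so they remain in $\Omega$ for all time. By Lemma 2(c), $dU(V)=2\lambda/\Delta$ is constant along them. A suitable $\lambda$ therefore leads to a point where $U=0$.

At that point $L|_E=\rho$. The nondegenerate plane $E$ contains the null vector $v\ne0$, and so contains a second null vector $Z$ with $\langle\Lambda,Z\rangle=2\langle v,Z\rangle\ne0$. If $\rho$ is real, we may take $Z$ real. The space $\operatorname{span}(\operatorname{Re}Z,\operatorname{Im}Z)$ then contradicts Lemma 7.

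**Step 2: steering the eigenvalues.** Fix a component of $\Omega$. Let $\rho_1,\dots,\rho_r$ be its simple moving eigenvalues. The local joint level sets of the multiple moving eigenvalues foliate the component, and they are totally geodesic by Lemma 2(b). Let $S$ be the universal cover of a leaf. If there are no multiple moving eigenvalues, the leaf is the whole component.

Consider all tuples $(\rho_1,\dots,\rho_r)$ that have the given pattern of real entries and conjugate pairs, and whose entries are distinct from each other, from the roots of $q$, and from the multiple eigenvalues on $S$. Let $Q$ be the connected component of this manifold into which $S$ maps.

If there is no multiple moving eigenvalue, let $\Phi=(\rho_i):S\to Q$. Otherwise fix one, $\mu$, of multiplicity $k\ge3$, and choose the leaf through a point where its function $U$ is nonzero. By Lemma 2(d), $U\ne0$ on all of $S$. So $w=\sqrt U$ is a nowhere zero function on $S$. It takes values in $\mathbb K=\mathbb R$ or $i\mathbb R$ if $\mu$ is real, and in $\mathbb K=\mathbb C$ otherwise. In this case let $\Phi=(\rho_i,w):S\to Q\times\mathbb K$.

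*We claim that $\Phi$ is onto.* Along a geodesic in $S$ with polynomial $I=I_{\dot\gamma}$,
$$\frac d{ds}(\Delta_i\dot\rho_i)=\frac{(F_iI)'(\rho_i)}{2\Delta_i},\qquad \frac d{ds}(\Delta_\mu\dot w)=0.\tag{12}$$
The first equation is the derivative of (6) when $\dot\rho_i\neq0$, and follows in general by continuity in the velocity. The second follows from Lemma 2(e). Here $\Delta_i$, $\Delta_\mu$ and $F_i$ are functions on $Q$.

Given $x\in S$ and a tangent vector $\dot y=(\dot\rho_i,\dot w)$ at $y=\Phi(x)$, choose a real vector $X$ with $d\Phi(X)=\dot y$ as follows. Take a combination of the $v_i$, the canonical vector $e_{k-1}$ of $\mu$, and its conjugate if $\mu$ is nonreal. This is possible by Lemma 2(c). By Lemmas 1 and 2(e),
$$\frac{I_X(z)}{\chi(z)}=\sum_i\frac{\Delta_i\dot\rho_i^2}{F_i(\rho_i)(z-\rho_i)}+\frac{\Delta_\mu\dot w^2}{(k-1)^2(z-\mu)^{k-2}},$$
plus the corresponding term for $\bar\mu$ if $\mu$ is nonreal. If there is no $\mu$, omit everything involving $w$.

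Thus $I_X$ depends only on $(y,\dot y)$. Solving (12) with this polynomial up to time $1$ defines, for small $\dot y$, a smooth map
$$\operatorname{Exp}(y,\dot y)=y+\dot y+O(|\dot y|^2).$$
It is defined for every $y$ in the target of $\Phi$, and does not depend on $x$.

The geodesic with initial velocity $X$ exists on $[0,1]$ by completeness. It cannot leave $\Omega$, because at a first exit time its characteristic polynomial would still be given by a point of $Q$. So $\operatorname{Exp}(y,\dot y)\in\Phi(S)$ whenever $y\in\Phi(S)$. By the inverse function theorem, each point of the target has a neighbourhood in which any two points are joined by $\operatorname{Exp}$. Hence $\Phi(S)$ is open and closed, which proves the claim.

Since $w$ never vanishes, **all moving eigenvalues on $\Omega$ are simple**.

We record a consequence. Write $\chi=\chi_0\prod_{i=1}^\ell(z-\rho_i)$. Take any real polynomial $P$ of degree less than $\ell$, and put $G_i=F_i\chi_0P$. Then every smooth curve in $Q$ satisfying
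$$(\Delta_i\dot\rho_i)^2=G_i(\rho_i)\neq0\qquad(i=1,\dots,\ell)\tag{13}$$
is the eigenvalue curve of a geodesic.

To see this, lift its initial velocity to $X\in\operatorname{span}(v_i)$. Then $\chi_0$ divides $I_X$, and (6) gives $I_X=\chi_0P$ by interpolation. The two curves now solve (12) with the same initial data. By completeness, the geodesic extends past any finite endpoint of the parameter interval.

**Step 3: the moving eigenvalues on $\Omega$ are real.** Suppose $\operatorname{Im}\rho_1>0$ and $\rho_2=\bar\rho_1$. Consider the boundary point of $Q$ where $\rho_1=\rho_2=2$ and the other entries are unchanged. By interpolation, choose $P$ so that at this point:

- every $G_i$ is nonzero;
- $G_i>0$ for the real entries $\rho_i$ with $i\ge3$;
- $G_1(2)\notin(-\infty,0]$.

Substitute $ds=\operatorname{Im}\rho_1\,d\sigma$ and choose square roots compatibly with conjugation. Then (13) becomes a smooth system near this boundary point, with
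$$\frac{d\rho_1}{d\sigma}=\frac{\sqrt{G_1(\rho_1)}}{2i\,\widehat\Delta},\qquad \widehat\Delta=\frac{\Delta_1}{\rho_1-\rho_2}.$$
At the boundary point $\widehat\Delta$ is real and nonzero, so this derivative is not real.

One half of the trajectory through that point therefore lies in $Q$, and it reaches the point in finite time $s$. Thus $2$ is an eigenvalue somewhere on $M$, a contradiction.

It follows that $q(z)=z(1-z)$, and that the moving eigenvalues on $\Omega$ lie in $(0,1)$.

**Step 4: $\ell=1$.** Otherwise, let $\rho_1<\rho_2$ be the two smallest moving eigenvalues, and fix $t$ between them. Consider the boundary point $\rho_1=\rho_2=t$, with the other entries unchanged. We construct a solution of (13) issuing from it at $s=0$. In both cases below, choose $P$ with $G_i>0$ there for $i\ge3$, and substitute $ds=(\rho_2-\rho_1)\,d\sigma$. Along the resulting geodesic, $D=(\rho_2-\rho_1)^2$ is smooth through $s=0$, since it is the discriminant of a cluster.

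*Case $F_1(t)F_2(t)>0$.* Choose $P$ with $G_1(t),G_2(t)>0$. The system is smooth in $\sigma$, and we choose signs so that $d\rho_1/d\sigma<0<d\rho_2/d\sigma$. Then $D\sim Cs$ with $C>0$, so $D<0$ for small $s<0$. These points have $\ell$ distinct moving eigenvalues, so they lie in $\Omega$. Two of these eigenvalues are nonreal, contrary to Step 3.

*Case $F_1(t)F_2(t)<0$.* Choose $P$ with $P(t)=0$ and $G_1'(t)<0<G_2'(t)$. This makes $\ell$ interpolation conditions in all. Put $\rho_1=t-y_1^2$ and $\rho_2=t+y_2^2$. The system becomes smooth in these variables, and we choose signs so that $dy_1/d\sigma$ and $dy_2/d\sigma$ are positive. Then $\rho_2-\rho_1\asymp\sigma^2$ and $s\asymp\sigma^3$. So $D\asymp s^{4/3}$, which contradicts smoothness.

**Step 5: the metric is definite.** Since $\ell=1$, all eigenvalues on $M$ are real and lie in $[0,1]$. On a component of $\Omega$, (9) holds, and (11) gives
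$$\langle v,v\rangle=\lambda\rho^\alpha(1-\rho)^{2-\alpha}$$
for constants $\lambda\ne0$ and $\alpha$. Replacing $L$ by $1-L$ if necessary, assume $\alpha\le1$.

Since $\langle v,v\rangle$ is a function of $\rho$, the unit speed gradient lines of $\rho$ are geodesics. They satisfy $\dot\rho^2=|\langle v,v\rangle|$, and they stay in $\Omega$ while $0<\rho<1$. Such a geodesic reaches $\rho=0$ in finite time. The boundedness in Lemma 4 then forces $\alpha=1$, so it also reaches $\rho=1$ in finite time.

Apply Lemma 4 at both ends. The signatures of $E_0$ and $E_1$ are constant in between, so $\lambda g>0$ on $E_0\oplus\mathbb Rv\oplus E_1$. This contradicts indefiniteness. ∎

## 6. The invariant plane in dimension two

Let $(M,g)$ be a complete Lorentzian surface with a nonaffine projective flow $\phi_\tau$. Write $\phi_\tau^*g=g_\tau=g_{B_\tau}$. The curve $B_\tau$ is the orbit of $1$ under a linear flow on $\mathcal S$, so it is analytic in $\tau$. We must show that it spans a plane.

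Let $\theta_\pm(x,\tau)\in\mathbb P(T_xM)$ be the null directions of $g_\tau$, labelled continuously in $\tau$ and locally in $x$. Note that $g$ is not flat: its universal cover would be the Minkowski plane, whose projective transformations are affine.

**Lemma 8.** *Let $g'$ be a metric on $M$ with the same unparametrized geodesics as $g$. If $\theta_+(x,\tau)$ is $g'$-null and $\partial_\tau\theta_+(x,\tau)\ne0$, then $g'$ is a constant multiple of $g_\tau$. The same holds for $\theta_-$.*

*Proof.* We may take $\tau=0$. On a small disc $W\ni x$, one null direction of $g'$ is $\theta_+(y,T(y))$, where $T$ is smooth and $T(x)=0$.

Fix $y\in W$. Work for the moment with the complete metric $g_{T(y)}$, and write $g'=(g_{T(y)})_L$. Let the vector field $X$ span $\theta_+(\cdot,T(y))$. Then $X_y$ is a null eigenvector of $L$. By (1) and Lemma 7 with $t=0$, at $y$ we have
$$Y\langle LX,X\rangle=\langle X,Y\rangle\langle\Lambda,X\rangle+2\langle LX,\nabla_YX\rangle=0$$
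for all $Y$. The function $g'(X,X)$ is a nonvanishing multiple of $\langle LX,X\rangle$, so it vanishes to second order at $y$. This means $dT(y)=0$. Hence $T\equiv0$.

Now write $g'=g_L$. The null geodesics tangent to $\theta_+(\cdot,0)$ on $W$ remain $g'$-null. So $L$ has a double eigenvalue $\rho$ on their union, which is open. Suppose $v=\operatorname{grad}\rho$ is nonzero at a point of $W$. By Lemma 7 it is tangent to one of these geodesics. Following that geodesic to a zero of $U$ contradicts Lemma 7, exactly as in Step 1 of §5.

So $\rho$ is constant on $W$, and $N=L-\rho(x)\in\mathcal S$ is parallel on $W$. If $N=0$ on $W$, we are done. Otherwise $N=\pm Z\otimes Z$ for a parallel null field $Z$, and $W$ is flat. We show that $M$ is then flat, which is impossible.

For small $\tau$, the solution $(\phi_\tau^*N)B_\tau$ has rank one and image $\theta_+(\cdot,\tau)$ on a smaller disc $W_0\ni x$. Its adjugate defines a global quadratic integral. Over $W_0$ this equals $\pm\zeta_\tau^2$, where $\zeta_\tau$ is a linear integral with kernel $\theta_+(\cdot,\tau)$.

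The linear integrals of a flat disc have a basis of three functionally independent functions. The $\zeta_\tau$ give infinitely many points of the corresponding projective plane. If no three of these points are collinear, then any five have independent squares, and $g$ has constant curvature by T4.

Otherwise there are global quadratic integrals $I_1,I_2,I_3$ that restrict to $\zeta^2,\zeta\zeta',\zeta'^2$ over $W_0$, with $\zeta,\zeta'$ independent. By unique continuation, $I_1I_3=I_2^2$ everywhere. No two of the $I_j$ are pointwise proportional over an open set, since their ratio would be an integral depending only on position, hence constant. So on a dense open set, $I_1$ and $I_3$ are locally, up to sign, squares of pointwise independent linear integrals. The corresponding Killing fields force the curvature to be constant.

In either case the curvature is constant, and it vanishes on $W$. ∎

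The set of $\tau$ for which $g_\tau$ is a constant multiple of $g$ is a proper closed subgroup of $\mathbb R$. So the $g_\tau$ are pairwise nonproportional for $\tau$ in some open interval $\mathcal T\ni0$. We claim that
$$\theta_+(x,\tau)\ne\theta_-(x,\tau')\qquad(x\in M,\ \tau,\tau'\in\mathcal T).\tag{14}$$

By Lemma 8, a value that either function takes at a noncritical parameter in $\mathcal T$ is taken by neither function at any other parameter in $\mathcal T$. Being analytic, each function is therefore constant or open on $\mathcal T$. If (14) failed, then $\tau\ne\tau'$ and neither function is constant, since the two differ at equal parameters. The images of disjoint neighbourhoods of $\tau$ and $\tau'$ would then share an interval, a contradiction.

Fix $\tau_0\in\mathcal T\setminus\{0\}$. Then $B_{\tau_0}$ has no negative eigenvalue. Otherwise, since $B_0=1$ and $\det B_\tau>0$, some intermediate $B_\tau(x)$ would have a negative double eigenvalue, and hence a null eigenvector $X$. Then $g_\tau(X,\cdot)$ would be a negative multiple of $g(X,\cdot)$. The labels $\pm$ are distinguished by the side on which the metric is positive. So $X$ would have opposite labels for $g$ and $g_\tau$, contrary to (14).

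Thus $1+cB_{\tau_0}$ defines a metric on $M$ for every $c>0$.

At some point $x$, one of the null directions has $\partial_\tau\theta(x,0)\neq0$. Otherwise $\partial_\tau B_\tau|_{0}$ would be pointwise scalar, hence constant by (1), and the flow would be affine.

For small $c>0$, the metric defined by $1+cB_{\tau_0}$ has a null direction $\theta(x,\tau(c))$, with $\tau(c)\to0$ as $c\to0$. By Lemma 8, $B_{\tau(c)}$ is a constant multiple of $1+cB_{\tau_0}$. In particular, the $\tau(c)$ are distinct. By analyticity, $B_\tau\in\operatorname{span}(1,B_{\tau_0})$ for all $\tau$. This plane is the span of an orbit, so it is invariant. This completes the proof of Theorem B. ∎
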